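\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,thmtools,thm-restate}
\usepackage{enumitem,algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\enc}{\mathsf{enc}}
\newcommand{\dec}{\mathsf{dec}}
\newcommand{\Get}{\mathsf{Get}}
\newcommand{\Try}{\mathsf{Try}}
\newcommand{\Red}{\mathsf{Red}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}
\DeclareMathOperator{\dist}{dist}

\title{Good codes that can be both encoded and decoded\\ in almost-linear time and polylogarithmic space}
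\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A sender (Alice) and a receiver (Bob) may both have far less memory than the length $n$ of their message. Cook and Moshkovitz gave asymptotically good codes that Alice can encode in time $n^{1+o(1)}$ and space $n^{o(1)}$, and different codes that Bob can decode within these bounds. They asked whether a single code can serve both parties. We show that it can. Our encoders and decoders are uniform and deterministic, have random access to their input, and run in time $n\cdot 2^{\widetilde O(\sqrt{\log n})}$ and space $\polylog(n)$. We obtain such algorithms for the following codes:
\begin{enumerate}[label=(\arabic*)]
\item Binary linear codes of rate arbitrarily close to $1$, correcting a constant fraction of adversarial errors.
\item Codes of rate $R-\eps$ over a constant-size alphabet, correcting a $\frac{1-R}{2}-\eps$ fraction of errors, and binary codes correcting errors up to half the Zyablov bound.
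\end{enumerate}
\end{abstract}

\tableofcontents

\section{Introduction}

Suppose that a device with very little working memory must copy a large file onto an unreliable disk, and that a similar device must later restore the file. Each device can read any location of its input, but it cannot use its output as scratch space. We would like a code of constant rate with two properties:
\begin{itemize}
\item \textbf{Efficient encoding.} The codeword is produced in almost-linear time and small space.
\item \textbf{Efficient decoding.} The file is recovered in almost-linear time and small space, even when an adversary has altered a constant fraction of the disk.
\end{itemize}

Time and space are each understood on their own. Spielman's codes can be encoded and decoded in linear time, and also in logarithmic space~\cite{Spi96,GK08}. However, the fast algorithms store linearly many intermediate values, and the small-space algorithms recompute these values at a polynomial cost in time.

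The two properties above are also understood on their own. Cook and Moshkovitz constructed explicit good codes with an encoder running in time $n^{1+o(1)}$ and space $\polylog(n)$~\cite{CM24}. They then gave deterministic decoders running in time $n^{1+o(1)}$ and space $n^{o(1)}$ for locally correctable codes~\cite{CM25}. These are different codes, and each comes with an efficient algorithm in one direction only. Finding one code with both was posed as an open problem~\cite{Mos24}. To our knowledge none was known, even allowing a randomized decoder, time $n^{1.01}$ and space $n^{0.01}$.

\paragraph{A code for both parties.} We solve this problem. Both of our algorithms are uniform and deterministic, and both use only polylogarithmic space. The rate can be any constant below $1$, and over large constant alphabets the error tolerance is essentially optimal.

\paragraph{Comparison to \cite{GGS24}.} Our use of checksums resembles that in the decoder of Gupta, Guruswami and Singhal for stream decodable codes. It learns a short, reliable checksum, compares each incoming block with that checksum, and throws away the blocks that fail. In their model the decoder has a single pass, and they prove that space $s$ forces length $\Omega(n^2/s)$. We have random access and want linear length. We compare blocks with checksums at every scale of the message, and we verify the checksums themselves in the same way. This turns errors into erasures, which we then recover at a small \emph{average} cost per bit. No locally correctable code is used.

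\subsection{The model definition}

Our algorithms are deterministic and uniform. They have read-only random access to the input and a write-only output tape that is written from left to right. Space refers to working memory, in bits. Polylogarithmic factors will not matter, so any standard random access machine will do.

An \emph{$(R,\delta)$-coding scheme} over an alphabet $\Sigma$ with time $T(n)$ and space $s(n)$ consists of two such algorithms. For all sufficiently large $n$:
\begin{itemize}
\item The encoder computes a map $\enc:\{0,1\}^n\to\Sigma^{m(n)}$ of rate $n/(m(n)\log|\Sigma|)\ge R$.
\item The decoder $\dec$ outputs $x$ when given any word that differs from $\enc(x)$ in at most $\delta m(n)$ positions.
\end{itemize}
Each algorithm must run in time $T(n)$ and space $s(n)$. These bounds include the construction of every object that the algorithm uses.

\subsection{Our results}

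Constants in asymptotic notation may depend on the fixed parameters $\rho,R,r,\eps$. Our main result is the following.

\begin{restatable}{theorem}{mainthm}\label{thm:main}
For every $\rho>0$ there are $\delta>0$ and a binary linear $(1-\rho,\delta)$-coding scheme with time
\[
n\cdot 2^{O\left(\sqrt{\log n}\,(\log\log n)^{3/2}\right)}
\]
and space $\polylog(n)$.
\end{restatable}

The second result improves the trade-off between rate and errors. Let $H_2$ denote the binary entropy function.

\begin{restatable}{theorem}{optthm}\label{thm:opt}
Fix $R,r\in(0,1)$ and a sufficiently small $\eps>0$. The following $\F_2$-linear schemes exist, with the time and space of Theorem~\ref{thm:main}.
\begin{itemize}
\item An $\left(R-\eps,\ \frac{1-R}{2}-\eps\right)$-coding scheme over an alphabet of constant size.
\item A binary $\left(Rr-\eps,\ \frac{1-R}{2}\,H_2^{-1}(1-r)-\eps\right)$-coding scheme.
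\end{itemize}
\end{restatable}

The first item is optimal up to $\eps$, by the Singleton bound. The second gives half the Zyablov bound. In particular, it tolerates any fraction of errors below $1/4$ at constant rate.

\subsection{Discussion and further directions}

\paragraph{The running time.} Our time bound is almost linear, but it is not $n\polylog(n)$. The factor $2^{\widetilde O(\sqrt{\log n})}$ comes from balancing the depth of the checksum recursion in Section~\ref{sec:cert} against the cost of one test. Better extractors alone would not remove it. We do not know whether one code can have an encoder and a decoder that both run in time $n\polylog(n)$ and space $\polylog(n)$.

\paragraph{List decoding.} We treat only unique decoding. It would be interesting to combine an efficient encoder with the list decoding guarantees of~\cite{CM26,FRW26}.

\subsection{Related work}

\paragraph{Encoding in small space.} A good code cannot be encoded in linear time and sublinear space~\cite{BM05}. Almost-linear time with polylogarithmic space is impossible if the message is accessed sequentially~\cite{CM24}. Like the encoder of~\cite{CM24}, which builds on G\'al et al.~\cite{GHK13}, ours hashes the message at all scales using efficiently invertible condensers, and reuses each expensive hash value many times.

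\paragraph{Decoding in small space.} Locally decodable codes, such as those of~\cite{KMRS17}, give efficient randomized decoders. Efficient deterministic decoders must be adaptive~\cite{Gro06}. The decoders of~\cite{CM25} use global passes over the received word to select a few good seeds for a local procedure. This approach was extended to list decoding in~\cite{CM26}. Fathollahi, Ron-Zewi and Wootters~\cite{FRW26} formalized it and reached list decoding capacity in time $n^{1+\tau}$ and space $n^\tau$, for any constant $\tau>0$. We also select seeds by global passes.

\paragraph{Relaxed local decoding.} A relaxed local decoder may answer ``don't know'' when it detects corruption~\cite{BGH06}. Kumar and Mon~\cite{KM24} construct good relaxed locally correctable codes by testing a nested sequence of blocks around the desired position. Cohen and Yankovitz~\cite{CY24} observe that the tests only have to work near a codeword, so that expander codes suffice. Section~\ref{sec:cert} uses both ideas. What is new there is an arrangement of the checks that admits an efficient encoder.

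\paragraph{Expander codes.} Section~\ref{sec:red} is a version of the error reduction of Sipser and Spielman~\cite{SS96,Spi96}. Section~\ref{sec:opt} uses the distance amplification of Alon, Edmonds and Luby~\cite{AEL95}, as in~\cite{GI05}, together with Forney's soft decoding~\cite{For66}.

\section{Overview of techniques}

Two parameters appear throughout: $\Lambda=2^{\Theta((\log\log n)^3)}$, the number of seeds in our hash families, and a much larger $b=2^{\widetilde O(\sqrt{\log n})}$. We can afford an overhead of $b^{O(1)}$.

\subsection{Turning errors into erasures}

Suppose that Bob holds a copy of a string $u$ with error density at most $1/b$. For each dyadic block of $u$, Alice supplies a checksum, consisting of parities of sets of about $b$ positions. If the error density in the block is between $1/(2b)$ and $1/b$, then many of these sets contain exactly one error, and comparing parities exposes the block. So a block that passes has density at most $1/(2b)$, and both of its halves again have density at most $1/b$. If all blocks containing a position pass, the smallest one has no errors at all. Otherwise Bob declares the position erased.

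This requires trustworthy checksums. We collect the checksums of all scales into one string $S(u)$, which is shorter than $u$ by a factor of about $b$, and protect $S(u)$ recursively. The recursion has depth $J=O(\log n/\log b)$. A step multiplies Alice's total work by only $\Lambda^2$. It multiplies Bob's work by only $\Lambda^{O(1)}$, since his tests read about $b$ bits of $u$ but only $\Lambda^{O(1)}$ bits of $S(u)$. We choose $b$ so that $\Lambda^J\le b^2$.

\subsection{Recovering the erasures}

Suppose that at most $2^k$ message bits are missing. Alice supplies the parities of the buckets in several partitions of the message into about $2^k$ buckets. For a good partition, most missing bits are alone in their bucket and can be solved for. About $\log n$ such rounds recover everything.

Bob cannot store the recovered bits, so he recomputes them on demand. This could double his total work in each round. To prevent that, we cap the cost of a bit in round $k$ at $O(n/2^k)$ and treat more expensive bits as still missing. The cap keeps the cost spread out, so a typical partition places only an $O(1/\log n)$ fraction of it in the buckets that must be scanned. In the end a few bits may be very expensive, but the average bit needs at most four verified reads.

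\subsection{Assembling the codeword}

Each string described so far has bits whose cost to Alice is roughly inversely proportional to its length. She repeats the bits of the short strings, so that the adversary cannot destroy any one string cheaply. Repeated bits are placed in consecutive rows of the codeword, so she computes each of them only once. An error reduction step bridges the gap between a constant error rate and the rate $b^{-O(1)}$ needed above.

Distance amplification normally permutes the codeword, which would separate the repeated bits. For Theorem~\ref{thm:opt} we use expanders whose edges are affine maps. These respect residues modulo every power of two, and that is enough to keep the repetitions together.

\section{Preliminaries}

\paragraph{Notation.}
\begin{itemize}
\item Logarithms are in base $2$, and $\dist$ denotes relative Hamming distance.
\item \emph{Small space} means $\polylog(n)$ space. We assume that $n$ is sufficiently large.
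\item A query to an oracle counts as one step until we substitute an implementation for it.
\item A \emph{$\gamma$-reader} for a string $u$ is a deterministic procedure that, on every input $i$, returns either $u_i$ or $\bot$, and returns $\bot$ on at most $\gamma|u|$ inputs.
\end{itemize}

\paragraph{Parameters.} For a sufficiently large absolute constant $C$, set
\begin{gather*}
\ell=\lceil\log n\rceil,\qquad N=2^\ell,\qquad \xi=\frac1{200\ell},\qquad g=4\lceil C\log^3\ell\rceil,\qquad \Lambda=2^g,\\
\beta=\lceil\sqrt{g\ell}\,\rceil,\qquad b=2^\beta,\qquad \eta=b^{-10}.
\end{gather*}
We freely use $\ell^{10}\le\Lambda$ and $\Lambda^{10}\le b= n^{o(1)}$. The time bound in Theorem~\ref{thm:main} is $Nb^{O(1)}$.

\begin{lemma}[Halving search]\label{lem:halve}
Let $f$ be a function on $\{0,\dots,2^e-1\}$. A point at which $f$ is at most its average can be found by computing $2e$ sums of $f$ over intervals.
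\end{lemma}
\begin{proof}
Repeatedly keep the half of the current interval that has the smaller sum.
\end{proof}

\subsection{Extractors, expanders and short codes}

Besides the Gilbert--Varshamov bound and Reed--Solomon codes, we use three known results. The first is Trevisan's extractor~\cite{Tre01}, as improved by Raz, Reingold and Vadhan~\cite{RRV02}. It is linear because it outputs bits of a linear encoding of the source, at positions determined by the seed (see also~\cite{CDS12}).

\begin{theorem}[\cite{RRV02}]\label{thm:ext}
There is a constant $c$ such that the following holds for all $k\le t$ and $\alpha\in(0,1/2)$ with $d:=\lceil c\log^3(t/\alpha)\rceil<k$. There are linear maps $A_y:\F_2^t\to\F_2^{k-d}$, for $y\in\{0,1\}^d$, computable in time $\poly(t/\alpha)$, such that $(y,A_y(X))$ is $\alpha$-close to uniform whenever $X$ has min-entropy at least $k$ and $y$ is uniform and independent of $X$.
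\end{theorem}

The next statement is obtained by taking powers of the $8$-regular Margulis--Gabber--Galil graph~\cite{GG81}; see \cite[Section 8]{HLW06}.

\begin{theorem}\label{thm:exp}
Let $\lambda>0$ and let $\Delta$ be a sufficiently large power of $8$. There are affine maps $\pi_1,\dots,\pi_\Delta$ of $\Z^2$, with integer coefficients and determinant $1$, such that for every $q$ the operator $f\mapsto\frac1\Delta\sum_a f\circ\pi_a$ has $\ell_2$ norm at most $\lambda$ on the mean-zero functions on $\Z_q^2$.
\end{theorem}

Let $G_q$ be the bipartite graph with a copy of $\Z_q^2$ on each side, in which the $a$-th edge of a left vertex $z$ goes to $\pi_a(z)$. By the expander mixing lemma, a left set and a right set, each of size at most $X$, span at most $\Delta X(X/q^2+\lambda)$ edges.

\begin{theorem}[Concatenated codes \cite{For66}]\label{thm:row}
For every $\rho>0$ there is $\delta_0>0$ such that, for all large $w$, some binary linear code with message length $w$ and length at most $(1+\rho)w$ can be constructed, encoded, and decoded from a $\delta_0$ fraction of errors in deterministic time $\poly(w)$.
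\end{theorem}

\section{Isolating hash families}

All of our parities come from one family of hash functions, a linear lossless condenser that refines an extractor. Given a map $h$, an element of a set $E$ is \emph{isolated} if no other element of $E$ has the same image.

\begin{lemma}\label{lem:hash}
Let $k\ge0$ and $k+g\le t\le\ell$. There are surjective linear maps $h_a:\F_2^t\to\F_2^{k+g}$, for $a\in[\Lambda]$, computable in time $\Lambda^{O(1)}$ and small space, with the following properties. Call a fiber of $h_a$ a \emph{bucket}, and a fiber of its first $\max(0,k-g)$ coordinates a \emph{group}.
\begin{enumerate}[label=(\arabic*)]
\item If $|E|\le2^k$, then on average over $a$, at most $\xi2^k$ elements of $E$ are not isolated.
\item If $2^{k-1}<|E|\le2^k$, then for at least half of the pairs consisting of a seed $a$ and one of its groups, the group contains an isolated element of $E$.
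\end{enumerate}
\end{lemma}

\begin{proof}
Let $m=\max(0,k-g/4)$. Apply Theorem~\ref{thm:ext} with min-entropy $k-1$ and error $\xi/30$. Since $C$ is large, after padding the seed and truncating the output we obtain maps $A_y:\F_2^t\to\F_2^m$ for $y\in\{0,1\}^{g/2}$. (If $m=0$, take the trivial maps.) A map that is not surjective has output at distance at least $1/2$ from uniform, so at most a $\xi/15$ fraction of the maps are not surjective. Replace these by a coordinate projection. The error is now at most $\xi/10$.

For $z\in\F_{2^{g/2}}$, let $P_z(i)=\sum_{j=1}^t i_jz^{j-1}$. This map is $\F_2$-linear in $i$, and two distinct inputs collide for at most an $\ell2^{-g/2}$ fraction of the $z$. For $a=(y,z)$, use Gaussian elimination to find a full-rank $(k+g)\times t$ matrix $h_a$ whose first $m$ rows are $A_y$ and whose row space contains the rows of $P_z$. This is possible because $m+g/2\le k+g\le t$.

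Let $2^{k-1}<|E|\le2^k$, and choose $a$ and $i\in E$ uniformly. Call a pair $(y,v)$ heavy if more than $2|E|/2^m$ elements of $E$ are mapped to $v$ by $A_y$. Let $p$ be the probability that $(y,A_y(i))$ is heavy. The heavy pairs have uniform measure at most $p/2$, so $p\le2\xi/10$. If $(y,A_y(i))$ is not heavy, then $i$ shares its fiber with at most $2^{g/4+1}$ elements of $E$. The probability that $P_z$ fails to separate $i$ from all of them is at most $2^{g/4+1}\ell2^{-g/2}\le\xi/10$. Hence $i$ is isolated with probability at least $1-3\xi/10$.

This proves (1), since enlarging $E$ to size $2^k$ cannot reduce the number of elements that are not isolated. For (2), the group of $i$ is determined by a prefix of $A_y(i)$, so the pair (seed, group of $i$) is $\xi/10$-close to uniform. The pairs whose group contains an isolated element therefore have uniform measure at least $1-4\xi/10\ge1/2$.
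\end{proof}

By completing $h_a$ to an invertible matrix, we identify each position with a bucket and an offset inside it. Thus we can step through a bucket or a group in a fixed cyclic order, in time $\Lambda^{O(1)}$ per element and small space.

\section{Checksums turn errors into erasures}\label{sec:cert}

\begin{definition}[$S(u)$]
Let $u\in\F_2^L$, where $L$ is a power of two with $b\le L\le N$. For each \emph{level} $t\in\{\beta,\dots,\log L\}$, cut $u$ into consecutive \emph{blocks} of length $2^t$. Identify the positions of each block with $\F_2^t$, and apply Lemma~\ref{lem:hash} with $k=t-\beta$. The string $S(u)$ lists the parity of $u$ on every bucket, for every level, block and seed. Each level contributes $L\Lambda^2/b$ bits. We pad with zeros so that $|S(u)|=L\Lambda^3/b$.
\end{definition}

A bucket has $b/\Lambda$ positions. A group has at most $b\Lambda$ positions and at most $\Lambda^2$ buckets.

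The \emph{checksum chain} of a string $u$, whose length is a power of two and at most $N$, is $u^0=u$, $u^1=S(u^0)$, and so on. It stops at the first $u^J$ of length less than $b$. Each step divides the length by $b/\Lambda^3\ge\sqrt b$, so
\begin{equation}\label{eq:depth}
J\le 2\ell/\beta\qquad\text{and}\qquad \Lambda^J\le 2^{2g\ell/\beta}\le b^2 .
\end{equation}

\begin{theorem}\label{thm:cert}
Suppose we have oracle access to words $\tilde u^j$ with $\dist(\tilde u^j,u^j)\le\eta$, for every member $u^j$ of the checksum chain of $u$. In time $Nb^{O(1)}$ and small space we can compute $\polylog(n)$ bits of advice that define a $(1/b)$-reader for $u$. The reader runs in time $b^{O(1)}$ and small space.
\end{theorem}

We first treat one step of the chain.

\begin{lemma}\label{lem:step}
Suppose we have oracle access to a word $\tilde u$ with $\dist(\tilde u,u)\le\eta$, and to a $\gamma'$-reader for $S(u)$. In time $Nb^{O(1)}$ and small space we can compute $O(\ell^3)$ bits of advice that define a $\gamma$-reader for $u$, where
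\[
\gamma=\eta b\Lambda^2+\Lambda^4\gamma'.
\]
This reader runs in time $b^{O(1)}$ and small space, and calls the reader for $S(u)$ at most $\Lambda^3$ times.
\end{lemma}

\begin{proof}
A \emph{test} at level $t$ is a seed together with one of its groups. The same test can be run on every block of that level. It \emph{fires} on a block if, for some bucket in the group, the reader for $S(u)$ returns either $\bot$ or a value different from the parity of $\tilde u$ on that bucket. A block is \emph{suspicious} if at least half of the tests at its level fire on it. Let $\varphi=\eta b\Lambda+\gamma'\Lambda^3$.

\begin{claim}\label{clm:fire}
At each level $t$, a block with more than $2^{t-\beta-1}$ and at most $2^{t-\beta}$ errors is suspicious. Moreover, a uniformly random test fires on a uniformly random block with probability at most $\varphi$.
\end{claim}
\begin{proof}
By Lemma~\ref{lem:hash}(2), for at least half of the tests some bucket contains exactly one error. The parity of $\tilde u$ on that bucket is wrong, while the reader returns the true parity or $\bot$. In both cases the test fires.

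A test can fire only if its group contains an error or the reader returns $\bot$ on one of its buckets. For each seed, the groups of all blocks partition the positions into equal parts of size at most $b\Lambda$. So the first event has probability at most $\eta b\Lambda$. Level $t$ occupies a $1/\Lambda$ fraction of $S(u)$, so the reader returns $\bot$ on at most a $\gamma'\Lambda$ fraction of its bits. The pairs (block, test) partition these bits into equal parts of size at most $\Lambda^2$. So the second event has probability at most $\gamma'\Lambda^3$.
\end{proof}

\begin{claim}\label{clm:select}
For each level we can find, in time $Nb^{O(1)}$ and small space, at most $3\ell$ tests such that some chosen test fires on every suspicious block, and each chosen test fires on at most a $3\varphi$ fraction of all blocks.
\end{claim}
\begin{proof}
Let $F$ be the average, over tests, of the number of blocks on which the test fires. Let $U$ be the set of suspicious blocks on which no test chosen so far fires. While $U$ is nonempty we have $F>0$, and we give each test $\theta$ the score
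\[
f(\theta)=\frac{|\{B\in U:\theta\text{ does not fire on }B\}|}{|U|}+\frac{|\{B:\theta\text{ fires on }B\}|}{4F}.
\]
The average score is at most $\frac12+\frac14$. Choose a test with score at most $3/4$. It fires on at most $3F$ blocks, which is at most a $3\varphi$ fraction by Claim~\ref{clm:fire}. It also shrinks $U$ by a factor of $3/4$ or better. Since initially $|U|\le2^\ell$, the set $U$ is empty after $3\ell$ choices.

We never store $U$. Instead we visit the blocks one at a time and run all tests on the current block. This determines whether the block is in $U$, and how much it contributes to $F$ and to the two numerators. Thus one pass, using a few counters, computes $|U|$, $F$, and the sum of $f$ over any interval of tests. A pass reads each position of $\tilde u$ once per seed, so it takes time $Nb^{O(1)}$. The number of tests is a power of two, and Lemma~\ref{lem:halve} finds the next test in $O(\ell)$ passes.
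\end{proof}

The advice is the list of chosen tests for all levels. On input $i$, the reader runs the chosen tests of each level on the block of that level containing $i$. It returns $\bot$ if any of them fires, and $\tilde u_i$ otherwise. There are at most $3\ell^2\le\Lambda$ tests, which gives the stated costs. The fraction of inputs with answer $\bot$ is at most $3\ell^2\cdot3\varphi\le\Lambda\varphi=\gamma$.

Suppose the reader returns $\tilde u_i$. Then no block containing $i$ is suspicious. We show by downward induction on $t$ that the level-$t$ block containing $i$ has at most $2^{t-\beta-1}$ errors. This block has at most $2^{t-\beta}$ errors: at the top level because $\eta\le1/b$, and at other levels because it lies inside the previous block. As it is not suspicious, Claim~\ref{clm:fire} improves the bound to $2^{t-\beta-1}$. At level $\beta$ the bound is $1/2$, so $\tilde u_i=u_i$.
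\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}]
Since $\eta|u^J|<1$, the word $\tilde u^J$ has no errors and gives a $0$-reader. Apply Lemma~\ref{lem:step} for $j=J-1,\dots,0$. By \eqref{eq:depth}, the final reader returns $\bot$ on a fraction of inputs that is at most
\[
\eta b\Lambda^2\sum_{j<J}\Lambda^{4j}\le\eta b\Lambda^{4J}\le\eta b^9=1/b.
\]
A call to any of these readers generates a recursion tree of depth at most $J$ with at most $2\Lambda^{3J}\le2b^6$ nodes. Each node does $b^{O(1)}$ work of its own and occupies small space. So every reader runs in time $b^{O(1)}$ and small space, and each of the $J$ preprocessing stages takes time $Nb^{O(1)}$.
\end{proof}

\section{Erasures can be recovered at constant average cost}\label{sec:erase}

In this section the message $x$ is padded with zeros to length $N$, and its positions are identified with $\F_2^\ell$. Let $k_0=\ell-\beta$.

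\begin{definition}[$\sigma_k$]
For $0\le k\le k_0$, take the maps of Lemma~\ref{lem:hash} with parameters $t=\ell$ and $k+1$. The string $\sigma_k$ lists the parity of $x$ on every bucket of every seed. Its length is $2^{k+1}\Lambda^2$, and each of its bits is a parity of $N/(2^{k+1}\Lambda)$ bits of $x$.
\end{definition}

\begin{theorem}\label{thm:erase}
Given oracle access to $(1/b)$-readers for $x,\sigma_0,\dots,\sigma_{k_0}$, we can output $x$ in order, in time $N\Lambda^{O(1)}$ and small space.
\end{theorem}

A \emph{read} is a call to one of the given readers. Let $\tau_k=16N/2^k$. Algorithm~\ref{alg:get} defines procedures $\Get_{k_0},\dots,\Get_{-1}$ in terms of seeds $a_{k_0},\dots,a_0$ that we choose below.

\begin{algorithm}[ht]
\caption{Recovering one message bit}\label{alg:get}
\begin{algorithmic}[1]
\State $\Get_{k_0}(i)$ calls the reader for $x$ on $i$.
\State $\Get_{k-1}(i)$ runs $\Try_{k,a_k}(i)$, but stops and returns $\bot$ rather than exceed $\tau_{k-1}$ reads.
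\Statex
\Function{$\Try_{k,a}$}{$i$}
\State $v\gets\Get_k(i)$. If $v\ne\bot$, \Return $v$.
\State $v\gets0$. Let $B$ be the bucket of $i$ under seed $a$ in the definition of $\sigma_k$.
\For{$i'\in B\setminus\{i\}$, in cyclic order starting after $i$}
\State $v'\gets\Get_k(i')$. If $v'=\bot$, \Return $\bot$. Otherwise $v\gets v+v'$.
\EndFor
\State Read the parity $p$ of $B$ from $\sigma_k$. If $p=\bot$, \Return $\bot$. Otherwise \Return $p+v$.
\EndFunction
\end{algorithmic}
\end{algorithm}

By induction, these procedures never return a wrong bit. Let $E_k$ be the set of inputs on which $\Get_k$ returns $\bot$. Let $c_k(i)$ be the number of reads made by $\Get_k(i)$, including those in recursive calls, so that $c_k(i)\le\tau_k$. Define $W_{k_0}=N$ and $W_{k-1}=W_k+120\xi N+2^k$. There are at most $\ell$ rounds, so every $W_k$ is at most $N+0.6N+2^{k_0+1}\le4N$. We maintain the invariant
\begin{equation}\label{eq:inv}
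|E_k|\le2^k\qquad\text{and}\qquad\sum_i c_k(i)\le W_k .
\end{equation}
It holds for $k=k_0$.

\begin{lemma}\label{lem:round}
Suppose that \eqref{eq:inv} holds for some $k\ge0$. For every seed $a$, running $\Try_{k,a}$ on all inputs takes at most $9N$ reads. For some seed it takes at most $W_{k-1}$ reads and returns $\bot$ at most $2^k/4$ times. Any such seed, used as $a_k$, gives \eqref{eq:inv} for $k-1$.
\end{lemma}

\begin{proof}
Say that a position $i$ \emph{collides} under $a$ if its bucket contains an element of $E_k\setminus\{i\}$. A scan of a bucket starts at an element of $E_k$ and stops no later than the next one. Hence, over all inputs, each position is scanned at most once, and only if it collides. The total number of reads is therefore at most
\[
W_k+2^k+X_a,\qquad\text{where}\quad X_a=\sum_{i\text{ collides under }a}c_k(i).
\]
Since $X_a\le W_k\le 4N$, the first statement follows.

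Let $\pi(i)$ be the probability that $i$ collides under a random seed. Let $I$ consist of $2^k$ positions with the largest values of $\pi$. A colliding element of $I$ is not isolated in $E_k\cup I$, a set of size at most $2^{k+1}$. So Lemma~\ref{lem:hash}(1) gives $\sum_{i\in I}\pi(i)\le\xi2^{k+1}$. It follows that $\pi(i)\le2\xi$ for all $i\notin I$. Using the cap $c_k(i)\le\tau_k$ on $I$, we get
\[
\mathbb E_a[X_a]=\sum_i c_k(i)\pi(i)\le\tau_k\cdot\xi2^{k+1}+2\xi\cdot4N=40\xi N .
\]

Let $Y_a$ be the number of inputs on which $\Try_{k,a}$ returns $\bot$. Such an input lies in $E_k$. Either it is not isolated in $E_k$, or it is isolated and the reader returns $\bot$ on the parity of its bucket. On average there are at most $\xi2^{k+1}$ inputs of the first kind. Inputs of the second kind use distinct bits of $\sigma_k$, so on average there are at most $|\sigma_k|/(b\Lambda)=2^{k+1}\Lambda/b\le\xi2^{k+1}$ of them. Thus $\mathbb E_a[Y_a]\le4\xi2^k$. By Markov's inequality, some seed has both $X_a\le120\xi N$ and $Y_a\le12\xi2^k\le2^k/4$.

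Finally, take any seed with at most $W_{k-1}$ reads and $Y_a\le2^k/4$. Stopping early does not increase the number of reads, and it affects at most $4N/\tau_{k-1}=2^k/8$ inputs. Hence $|E_{k-1}|\le2^k/4+2^k/8\le2^{k-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:erase}]
For $k=k_0,\dots,0$, try each seed on all inputs, counting the reads and the answers $\bot$. Store a seed that meets the two bounds of Lemma~\ref{lem:round}. This takes at most $9N\Lambda\ell$ reads in all. At the end $|E_{-1}|\le1/2$, so $\Get_{-1}$ returns $x_i$ for every $i$. We run it on all positions in order, using at most $4N$ further reads.

The recursion has depth $O(\ell)$. Each frame holds a few indices and a counter of its reads. If the next read would exceed the limits of several frames, we stop the outermost of them. Only $\poly(\ell)$ procedure calls occur between consecutive reads, so the time and space are as claimed.
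\end{proof}

\section{Codes with an efficient encoder and an efficient decoder}\label{sec:code}

We now prove our main theorem, restated here.

\mainthm*

We assume that $\rho\le1/4$ and obtain rate $1-5\rho$, which suffices after rescaling $\rho$.

\subsection{Error reduction}\label{sec:red}

Theorem~\ref{thm:cert} needs error rate $\eta$, whereas the channel has a constant error rate. The next two lemmas close this gap.

\begin{lemma}\label{lem:red}
There are constants $Q,m_0$ and $0<\delta_1<1/m_0$, depending on $\rho$, such that for every $m\ge m_0$ there are a linear map $H:\F_2^m\to\F_2^{m'}$, with $m'\le\rho m$, and a map $\Red:\F_2^m\times\F_2^{m'}\to\F_2^m$ with the following properties. Each output bit of either map is computed from at most $Q$ input bits in time $\polylog(m)$. If $\dist(\tilde u,u)\le\alpha$ and $\dist(\tilde v,Hu)\le\alpha$, where $\alpha\le\delta_1$, then $\dist(\Red(\tilde u,\tilde v),u)\le\alpha/2$.
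\end{lemma}

\begin{proof}
By the Gilbert--Varshamov bound, there is $\zeta>0$ such that for all large $\Delta$ some systematic binary linear code has $\Delta$ message bits, $\lfloor\rho\Delta/4\rfloor$ check bits, and distance at least $17s$, where $s=\zeta\Delta$. Fix such a $\Delta$ for which Theorem~\ref{thm:exp} holds with $\lambda=\zeta/32$. Let $m_0=6\Delta$, $\delta_1=\min(\zeta^2/96,\,1/(2m_0))$ and $q=\lceil\sqrt{m/\Delta}\,\rceil$. Then $m\le q^2\Delta\le2m$.

Write $u$ on the edges of $G_q$, with known zeros on the unused edges. The string $Hu$ lists, for each of the $2q^2$ vertices, the check bits of the word on its edges. So $m'\le\rho m$. To compute $\Red$, each vertex looks at its received edge bits and check bits. If they are within Hamming distance $s$ of a codeword, the vertex proposes to flip the edges that disagree with that codeword. An edge is flipped if at least one endpoint proposes it.

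Let $Z\le3\alpha m$ be the sum, over vertices, of the number of errors that the vertex sees. A vertex that sees at most $s$ errors proposes exactly its wrong edges. A vertex that proposes a correct edge has found a wrong codeword, so it sees at least $16s$ errors and makes at most $s$ proposals. Hence at most $Z/16$ correct edges are flipped.

A wrong edge survives only if both endpoints see more than $s$ errors. There are at most $X=Z/s$ such vertices, and $X/q^2\le3\alpha/\zeta\le\zeta/32$. By the mixing lemma they span at most $\Delta X(\zeta/32+\lambda)=Z/16$ edges. In total at most $Z/8\le\alpha m/2$ errors remain.
\end{proof}

The \emph{reduction chain} of a string $u$ is $u,Hu,H^2u,\dots$, where each step uses the map for the current length. It stops after $10\beta$ steps, or earlier if the length drops below $m_0$.

\begin{lemma}\label{lem:chain}
Let $|u|\le N$. Given oracle access to words within distance $\delta_1$ of the members of the reduction chain of $u$, we can compute any bit of a fixed word within distance $\eta$ of $u$ in time $b^{O(1)}$ and small space.
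\end{lemma}

\begin{proof}
Let $w^j_0$ be the given word for $H^ju$. For $i+j<10\beta$, define $w^j_{i+1}=\Red(w^j_i,w^{j+1}_i)$. The exception is a member of length less than $m_0$. Its given word has no errors because $\delta_1m_0<1$, and we set $w^j_{i+1}=w^j_0$. By induction on $i$, we have $\dist(w^j_i,H^ju)\le\delta_12^{-i}$ whenever $i+j\le10\beta$. So $w^0_{10\beta}$ is within distance $\eta$ of $u$. One of its bits is computed by a recursion of depth $10\beta$ and branching $Q$, and $Q^{10\beta}=b^{O(1)}$.
\end{proof}

\subsection{Statement of encoding scheme}

Let $\cU$ be the list of all members of the checksum chains of the padded message and of $\sigma_0,\dots,\sigma_{k_0}$, except that $x$ itself is listed without its padding. Every string of $\cU$ other than $x$ has length at most $N\Lambda^3/b$. Let $\cV$ be the list of all members of the reduction chains of the strings in $\cU$. By \eqref{eq:depth}, $\cV$ has at most $(\ell+1)(2\ell/\beta+1)(10\beta+1)\le\ell^3$ entries, and
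\[
\sum_{v\in\cV}|v|\le\frac{n+\ell^3N\Lambda^3/b}{1-\rho}\le(1+2\rho)n .
\]

\begin{definition}[$\enc(x)$]
Let $M$ be the largest power of $4$ that is at most $n/\ell^4$. Form a table with rows $0,\dots,M-1$, in which each $v\in\cV$ has its own columns.
\begin{itemize}
\item If $|v|\ge M$, call $v$ \emph{long}. Pad it with zeros and write $\lceil|v|/M\rceil$ consecutive bits of it in each row.
\item If $|v|<M$, call $v$ \emph{short}. Pad it with zeros to the least power of four $m_v\ge|v|$. It occupies one column, with each bit repeated in $M/m_v$ consecutive rows.
\end{itemize}
The codeword $\enc(x)$ is obtained by encoding each row with the code of Theorem~\ref{thm:row}.
\end{definition}

Every step is linear in $x$. The width $w$ of the table satisfies $n\le wM\le(1+2\rho)n+\ell^3M\le(1+3\rho)n$, so $w=\Theta(\ell^4)$. The codeword has length at most $(1+\rho)(1+3\rho)n\le(1+5\rho)n$, as required.

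For use in Section~\ref{sec:opt}, we let the encoder produce its rows in other orders too. An ordering of the rows is \emph{nested} if, for all $j$ and $p$, the rows with numbers in $[p4^j,(p+1)4^j)$ appear consecutively. The usual order is nested.

\begin{lemma}\label{lem:enc}
If the rows of $\enc(x)$ are requested one at a time in a nested order, they can all be produced in total time $Nb^{O(1)}$ and small space.
\end{lemma}

\begin{proof}
Each $v\in\cV$ is obtained from $x$ by at most one map $x\mapsto\sigma_k$, then at most $2\ell/\beta$ applications of $S$, and then at most $10\beta$ applications of $H$. An output bit of these maps is a parity of at most $N/(2^{k+1}\Lambda)$, $b/\Lambda$ and $Q$ input bits, respectively. Let $\kappa(v)$ be the product of these bounds over all the steps. Depth-first evaluation, with one running parity per step, computes a bit of $v$ in time $\kappa(v)\Lambda^{O(1)}$ and small space.

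The quantity $|v|\kappa(v)$ is at most $N$ for $x$ and equals $N\Lambda$ for $\sigma_k$. An application of $S$ multiplies it by $(\Lambda^3/b)(b/\Lambda)=\Lambda^2$. An application of $H$ multiplies it by at most $Q$. By \eqref{eq:depth},
\[
|v|\kappa(v)\le N\Lambda\cdot b^4\cdot Q^{10\beta}=Nb^{O(1)} .
\]
For each short string the encoder remembers the most recently used bit and its index. In a nested order, all rows containing a given bit are consecutive. Therefore each bit of each $v\in\cV$ is computed just once. Encoding a row takes $\poly(w)=\polylog(n)$ further time and space.
\end{proof}

\subsection{Statement of decoding scheme}

Let $\delta_2=\delta_1/12$ and $\delta=\delta_0\delta_2$. Suppose that the received word is within distance $\delta$ of $\enc(x)$. Whenever Bob needs an entry of the table, he decodes its row by Theorem~\ref{thm:row}, taking the row to be zero if decoding fails. At most a $\delta_2$ fraction of the rows of this received table are wrong.

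\begin{lemma}\label{lem:copy}
In time $N\polylog(n)$ and small space, Bob can compute $\polylog(n)$ bits of advice that give him access to a word within distance $\delta_1$ of each $v\in\cV$. Each access takes time $\polylog(n)$.
\end{lemma}

\begin{proof}
A long string is read directly. It has at most $\delta_2M\lceil|v|/M\rceil\le2\delta_2|v|$ errors.

Let $v$ be short, and regard it as padded to length $m_v$. For $0\le c<M/m_v$, let $v_c$ be the word formed by the $c$-th received copy of each bit. On average over $c$, we have $\dist(v_c,v)\le\delta_2$. Let $v^*$ be the coordinatewise majority of the $v_c$, with ties broken to $0$. Then $\dist(v^*,v)\le2\delta_2$. The majority minimizes the average distance to the $v_c$, so the average of $\dist(v_c,v^*)$ is at most $\delta_2$.

Bob can sum $\dist(v_c,v^*)$ over any interval of $c$ with $O(M)$ table accesses. For each bit in turn, he computes the majority and counts the copies in the interval that disagree with it. By Lemma~\ref{lem:halve}, he finds and stores an index $c$ with $\dist(v_c,v^*)\le\delta_2$. The word $v_c$ then has at most $3\delta_2m_v\le\delta_1|v|$ errors.
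\end{proof}

Bob's decoder $\dec$ has four layers, each of which serves as the oracle for the next.
\begin{enumerate}[label=(\arabic*)]
\item Lemma~\ref{lem:copy} gives words within distance $\delta_1$ of all strings in $\cV$.
\item Lemma~\ref{lem:chain} gives words within distance $\eta$ of all strings in $\cU$. Bob supplies the zero padding of $x$ himself, which does not increase the distance.
\item Theorem~\ref{thm:cert} gives $(1/b)$-readers for $x,\sigma_0,\dots,\sigma_{k_0}$.
\item Theorem~\ref{thm:erase} outputs $x$. Bob omits the padding.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:main}}

We checked linearity and the rate after defining $\enc$, and Lemma~\ref{lem:enc} gives the encoder. The conclusion of each layer of $\dec$ is the hypothesis of the next, so $\dec$ outputs $x$. A query to any of the first three layers takes time $b^{O(1)}$, counting queries to the layer below as single steps. There are only four layers, so the same bound holds once the oracles are implemented. The preprocessing is performed for at most $\ell^3$ strings, and both it and the last layer take $Nb^{O(1)}$ steps. The total time is therefore $Nb^{O(1)}$. The memory holds $\polylog(n)$ bits of advice and the work space of four small-space procedures. Since $\log b=O(\sqrt{\log n}\,(\log\log n)^{3/2})$, the theorem follows. \qed

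\section{Approaching the Singleton bound}\label{sec:opt}

It remains to prove our second result.

\optthm*

\begin{proof}
Start with the code of Section~\ref{sec:code}, with rate at least $1-\eps/2$ and decoding radius $\delta$. It has $M=4^e$ encoded rows, each of the same length $w'=\Theta(\ell^4)$. Choose $\lambda$ with $\lambda^2/\eps^2\le\delta/2$, and take a large constant $\Delta=2^s$ as in Theorem~\ref{thm:exp}. We use two codes of constant size.
\begin{itemize}
\item A Reed--Solomon code over $\F_{2^s}$ of length $\Delta$ and dimension $K=\lceil R\Delta\rceil$. Its distance exceeds $(1-R)\Delta$.
\item An $\F_2$-linear inner code from $\F_{2^s}^\Delta$ to $\Sigma^{n_0}$, with minimum distance $D$. For the first item, it is the identity, with $\Sigma=\F_{2^s}^\Delta$ and $n_0=D=1$. For the second, it is a binary Gilbert--Varshamov code of rate at least $r$ with $D/n_0\ge H_2^{-1}(1-r)-\eps$.
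\end{itemize}

\paragraph{The code.} Let $q_0=\lceil\sqrt{w'/(Ks)}\,\rceil$ and $q=2^eq_0$. Pad each encoded row to $q_0^2$ pieces of $Ks$ bits, which lengthens it by a factor $1+o(1)$. Number the residue classes of $\Z_q^2$ modulo $2^e$ as follows. The $j$-th most significant base-$4$ digit of the number of the class of $(z_1,z_2)$ is formed by the $j$-th least significant bits of $z_1$ and $z_2$. Each class has $q_0^2$ elements. Give the pieces of row $p$ to the left vertices of $G_q$ in class $p$.

Each left vertex encodes its piece by the Reed--Solomon code and sends the $a$-th symbol along its $a$-th edge. Each right vertex applies the inner code to the $\Delta$ symbols that it receives, ordered by $a$. The codeword lists the results class by class. The rate is at least $R-\eps$ in the first case and $Rr-\eps$ in the second.

\paragraph{Encoding.} The right vertices of a class $p$ depend only on the $\Delta$ rows $\pi_a^{-1}(p)$. Under our numbering, an aligned interval of $4^{e-j}$ rows is exactly a residue class modulo $2^j$. The map $\pi_a^{-1}$ is an invertible affine map over $\Z$, so it permutes the residue classes modulo $2^j$ for every $j$. Hence, for each $a$, the sequence $\pi_a^{-1}(0),\dots,\pi_a^{-1}(M-1)$ is a nested order. Alice runs $\Delta$ copies of the algorithm of Lemma~\ref{lem:enc} side by side, and stores the current row of each.

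\paragraph{Decoding.} Suppose the fraction of errors is at most $\left(\frac{1-R}2-\eps\right)D/n_0$. In both cases this is at least the claimed radius. For a right vertex $z$, let $e_z$ be the number of errors in its block. Let $\hat c_z$ be a nearest inner codeword, at Hamming distance $d_z\le e_z$ from the block, and set $\omega_z=\min(1,2d_z/D)$. Define $p_z=\omega_z/2$ if $\hat c_z$ is correct, and $p_z=1-\omega_z/2$ otherwise.

We claim that $p_z\le e_z/D$. If $\hat c_z$ is correct or $\omega_z=1$, then $p_z=\omega_z/2\le d_z/D$. Otherwise $p_z=1-d_z/D$ and $e_z\ge D-d_z$. So the average of $p_z$ is at most $\frac{1-R}2-\eps$. By Theorem~\ref{thm:exp} and Chebyshev's inequality, for all but a $\lambda^2/\eps^2\le\delta/2$ fraction of the left vertices, the average of $p_z$ over their neighbors is less than $\frac{1-R}{2}$. Call these left vertices good.

A left vertex selects the Reed--Solomon codeword of least cost. An edge to $z$ costs $\omega_z/2$ if the codeword agrees with the symbol that $\hat c_z$ assigns to that edge, and $1-\omega_z/2$ otherwise. For the true codeword this cost is at most $p_z$. So at a good vertex the true codeword has total cost less than $(1-R)\Delta/2$. On an edge where two codewords differ, their costs sum to at least $1$. Every other codeword therefore costs more than $(1-R)\Delta/2$, and a good vertex recovers its piece.

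After removing the padding, Bob has access to a word within distance $\delta$ of $\enc(x)$, at a cost of $\polylog(n)$ time per bit. He runs the decoder of Theorem~\ref{thm:main} on this word.
\end{proof}

\end{document}
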